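\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\proj}{\mathbf{P}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Card}{Card}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Liouville measure and volume growth of Hilbert geometries}
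\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Liouville measure of a closed strictly convex projective $n$-manifold has exactly $n$ ergodic components, unless the structure is hyperbolic, and that these components correspond to $n$ independent linear forms of critical exponent $1$. The same method shows that the asymptotic volume of Hilbert balls is given by the centro-projective area for every convex body, which was known for $\mathcal C^{1,1}$ boundaries and in the plane.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Liouville measure and volume growth}

The geodesic flow of a closed negatively curved Riemannian manifold preserves the Liouville measure, and a classical theorem of Hopf and Anosov says that this measure is ergodic.

Convex projective geometry provides deformations of hyperbolic manifolds of a different kind. A properly convex open set $\Omega\subset\proj(\R^{n+1})$, $n\geq 2$, carries a Finsler metric, the \emph{Hilbert metric}, which is hyperbolic when $\Omega$ is an ellipsoid. A discrete group $\G$ of projective transformations \emph{divides} $\Omega$ if it preserves $\Omega$ with compact quotient $M=\G\backslash\Omega$. When $\Omega$ is strictly convex, Benoist \cite{Ben04} proved that the geodesic flow on the unit tangent bundle $SM$ is Anosov. He also proved that it preserves no measure in the Lebesgue class of $SM$, unless $\Omega$ is an ellipsoid. The ergodic theory of this flow has therefore been developed around other measures, such as the measure of maximal entropy and the Sinai--Ruelle--Bowen (SRB) measures \cite{Cra09,Cra14,FK26}.

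A Liouville measure exists nevertheless. To a Borel subset $E$ of the unit \emph{cotangent} bundle, assign the symplectic volume of $\{\tau\eta\mid \eta\in E,\ 0<\tau<1\}$. The Legendre transform is a homeomorphism from $SM$ to the unit cotangent bundle, and the \emph{Liouville measure} $L$ is the resulting measure on $SM$. It projects to a multiple of the Holmes--Thompson volume of $M$. Since the Legendre transform is not $\mathcal C^1$, the usual arguments do not apply to $L$.

\begin{question}\label{q:liouville}
Is the Liouville measure of a closed strictly convex projective manifold invariant and ergodic under the geodesic flow? If it is not ergodic, what are its ergodic components?
\end{question}

The lack of regularity is also an obstacle for the volume of large balls. Tholozan \cite{Tho17} and Vernicos--Walsh \cite{VW21} showed that its exponential growth rate is at most $n-1$ in every Hilbert geometry. Berck, Bernig and Vernicos \cite{BBV10} found the exact asymptotics in terms of an integral over $\partial\Omega$, the \emph{centro-projective area}. This integral makes sense for every convex body, but their proof requires that $\partial\Omega$ be $\mathcal C^{1,1}$ or that $n=2$.

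\begin{question}\label{q:volume}
Does the formula of Berck--Bernig--Vernicos hold for every convex body, in every dimension?
\end{question}

To our knowledge, both questions are open for $n\geq 3$. The second is the case left aside in \cite{BBV10}; we have not seen the first stated as a conjecture. We answer both by means of an idea of Glorieux, Monclair and Tholozan \cite{GMT}. They replace $\partial\Omega$ by the \emph{symmetric boundary}, the set of pairs formed by a boundary point and a supporting hyperplane at that point. Convexity makes this set spacelike for a form of split signature, hence Lipschitz, and they deduce from this a bound on the Hilbert critical exponent.

\subsection{Main results}

\begin{theo}\label{t:main}
Let $M=\G\backslash\Omega$ be a closed manifold of dimension $n\geq 2$, where $\Omega$ is strictly convex and is not an ellipsoid. Then the Liouville measure is invariant under the geodesic flow and has exactly $n$ ergodic components:
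\[L=m_1+\dots+m_n~,\]
where the $m_j$ are nonzero, ergodic, mutually singular and of full support.
\end{theo}

In particular, the Liouville measure of a closed strictly convex projective manifold is ergodic if and only if the structure is hyperbolic. The measures $m_j$ are explicit (Proposition \ref{p:liouville}), and $m_n$ and $m_1$ are the forward and backward SRB measures. For surfaces these are the only components, and the theorem is known in substance through the Liouville currents of Hitchin representations, see \cite{BCLS18}. The measures $m_2,\dots,m_{n-1}$ appear to be new.

Let us discuss the counting estimate behind this theorem, and then Question \ref{q:volume}.

\subsubsection*{Critical exponents}

Denote by $\mu(g)=(\mu_1(g)\geq\dots\geq\mu_{n+1}(g))$ the logarithms of the singular values of $g\in\SL^\pm(n+1,\R)$, and by $\alpha_i(v)=v_i-v_{i+1}$ the simple roots. For $1\leq j\leq n$, set
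\[\phi_j=\sum_{i=1}^n \vert i-j\vert\,\alpha_i~.\]
These $n$ forms are linearly independent. We write $d_\Omega$ for the Hilbert distance and fix a point $o\in\Omega$.

\begin{theo}\label{t:counting}
Let $\G\subset\SL^\pm(n+1,\R)$ be a discrete group preserving a properly convex open set $\Omega$, and let $1\leq j\leq n$. There is a constant $C$ such that, for all $r\geq 0$,
\[\sum_{r\leq d_\Omega(o,\g o)\leq r+1}e^{-\phi_j(\mu(\g))}\leq C~.\]
If $\G$ divides $\Omega$, there are also $R,c>0$ such that, for all $r\geq0$,
\[\sum_{\vert d_\Omega(o,\g o)-r\vert\leq R}e^{-\phi_j(\mu(\g))}\geq c~.\]
\end{theo}

This theorem requires neither strict convexity nor irreducibility. Recall that the critical exponent $\delta_\phi(\G)$ of a linear form $\phi$ is the abscissa of convergence of the series $\sum_\g e^{-s\phi(\mu(\g))}$.

\begin{coro}\label{c:exponent}
If $\G$ divides a strictly convex set $\Omega\subset\proj(\R^{n+1})$, then
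\[\delta_{\phi_1}(\G)=\dots=\delta_{\phi_n}(\G)=1~.\]
\end{coro}

This is the analog, for divisible convex sets, of the theorem of Potrie--Sambarino \cite{PS17} that every simple root has critical exponent $1$ on a Hitchin component. The two extreme cases were known: $\phi_n$ is the unstable Jacobian and $\phi_1$ is its dual, see \cite{PS17} and the generalization by Pozzetti--Sambarino--Wienhard \cite{PSW23}. The first new case is the identity $\delta_{\alpha_1+\alpha_3}(\G)=1$ in dimension $3$.

For any discrete group preserving $\Omega$ and any $v$ in the Weyl chamber, the upper bound of Theorem \ref{t:counting} gives
\[\Card\{\g\in\G\mid \norm{\mu(\g)-v}\leq 1\}\leq C'\exp\sum_{i=2}^n\min(v_1-v_i,\ v_i-v_{n+1})~,\]
because the sum in the exponent equals $\min_j\phi_j(v)$. This is a bound on Quint's growth indicator \cite{Qui02}, similar to the one obtained for Hitchin groups in \cite{KMO24}. Estimating each minimum by an average, one recovers the bound $n-1$ on the Hilbert critical exponent \cite{Cra09,Tho17,GMT}.

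\subsubsection*{Volume of balls}

Suppose that $\Omega$ is the interior of a convex body $K\subset\R^n$ and that $o=0$. For $p\in\partial K$, define $a(p)>0$ by $-a(p)p\in\partial K$. By Alexandrov's theorem, almost every $p$ has an outer unit normal $\nu(p)$ and a Gauss curvature $k(p)$.

\begin{theo}\label{t:volume}
Let $K\subset\R^n$, $n\geq2$, be any convex body containing $0$ in its interior. For both the Busemann and the Holmes--Thompson volume,
\[\lim_{r\to+\infty}\frac{\Vol B_\Omega(o,r)}{\sinh^{n-1}r}=\frac1{n-1}\int_{\partial K}\sqrt{k(p)}\left(\frac{2a(p)}{(1+a(p))\pair{p}{\nu(p)}}\right)^{\frac{n-1}2}\dd p~.\]
\end{theo}

The integral on the right is the centro-projective area. Thus Hilbert balls have volume comparable to that of hyperbolic balls if and only if $k>0$ on a set of positive measure. The theorem is the counterpart in Hilbert geometry of the theorem of Sch\"utt--Werner on floating bodies \cite{SW90}.

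\subsection{Further results and strategy of the proof}

Section \ref{s:background} collects the background. It includes the curvature measures $\Theta_1,\dots,\Theta_n$ on the symmetric boundary, which range from the Gauss curvature measure $\Theta_1$ to the surface area $\Theta_n$.

The upper bound of Theorem \ref{t:counting} is proved in Section \ref{s:upper}. To each group element we attach a set of pairs (vector, linear form) close to the symmetric boundary. By the spacelike property, these sets remain essentially disjoint after projection along a totally isotropic subspace, and we compare volumes. Pairing regions of a convex body with regions of its dual is also a tool in polytope approximation \cite{AAFM22}.

In Section \ref{s:lower}, we refine $\Theta_j$ to a measure with values in the nonnegative symmetric tensors on $\Lambda^j\R^{n+1}$, which transforms simply under projective maps. This gives a shadow lemma in the style of Sullivan \cite{Sul79}, and the lower bound. These measures resemble those of Kusuoka \cite{Kus89}, and we use irreducibility as in the thermodynamic formalism of matrix products \cite{FK11}.

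Section \ref{s:ergodic} contains the proof of Theorem \ref{t:main}. We express $L$ as a sum of pairings between curvature tensors at the two ends of a geodesic. We also obtain the following description of the boundary.

\begin{theo}\label{t:curvature}
Let $\G$ divide a strictly convex set $\Omega$ which is not an ellipsoid. Then the measures $\Theta_1,\dots,\Theta_n$ are $\G$-ergodic and mutually singular. At almost every point of the symmetric boundary, each principal curvature is $0$ or $\infty$, and every number $0,\dots,n-1$ of infinite curvatures occurs on a set of positive measure.
\end{theo}

The singularity of $\Theta_1$ with respect to $\Theta_n$ is due to Benoist \cite{Ben04}. Schneider \cite{Sch15} found the same pattern of curvatures for Baire generic convex bodies. We do not determine the ergodic components when $\Omega$ is not strictly convex.

Finally, in Section \ref{s:volume}, the upper bound for $j=1$ provides an $L^2$ estimate on the volume density. This replaces the $\mathcal C^{1,1}$ hypothesis of \cite{BBV10} and proves Theorem \ref{t:volume}.

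\section{Background}\label{s:background}

We fix notation for Cartan projections in Section \ref{ss:cartan} and for Hilbert geometries in Section \ref{ss:frames}. The symmetric boundary is described in Section \ref{ss:boundary}, and the results we need on divisible convex sets are stated in Section \ref{ss:divisible}. We write $A\lesssim B$ if $A\leq CB$ for a constant $C$ depending only on the fixed data, and $A\asymp B$ if $A\lesssim B\lesssim A$.

\subsection{Cartan projections}\label{ss:cartan}

Let $V=\R^{n+1}$ with its Euclidean norm, and let $G=\SL^\pm(V)$. An element $g\in G$ acts on $V^*$ by $g^{-T}$. We have
\[\phi_j(v)=\sum_{i=2}^j(v_1-v_i)+\sum_{i=j+1}^n(v_i-v_{n+1})~.\]
Since $\sum_i\mu_i(g)=0$, it follows that
\begin{equation}\label{e:weight}
w_j(g):=e^{-\phi_j(\mu(g))}=\frac{\norm{\Lambda^jg}^2}{\norm{g}^{j}\,\norm{g^{-1}}^{n+1-j}}~,
\end{equation}
and that $\norm{\Lambda^{n+1-j}g^{-T}}=\norm{\Lambda^jg}$. Conjugating a group changes its Cartan projections by a bounded amount, so we are free to choose coordinates.

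\subsection{Hilbert geometries and frames}\label{ss:frames}

From now on, $\Omega$ is the interior of a convex body $K\subset\R^n$ and $o=0\in\Omega$. Let $\mathcal C\subset V=\R^n\times\R$ be the closed cone over $K\times\{1\}$. Set $\hat o=(0,1)$, and let $\hat o^*\in V^*$ be the last coordinate. Projective automorphisms of $\Omega$ are identified with the elements of $G$ that preserve $\mathcal C$.

The Hilbert norm of a vector $v$ at $p\in\Omega$ is $\frac12(t_+^{-1}+t_-^{-1})$, where $t_\pm>0$ are defined by $p\pm t_\pm v\in\partial K$. For $x,x'$ in the interior of $\mathcal C$, the associated distance is given by
\[e^{2d_\Omega([x],[x'])}=\inf\{t\mid tx'-x\in\mathcal C\}\cdot\inf\{t\mid tx-x'\in\mathcal C\}~.\]
Let $\omega_n$ be the volume of the Euclidean unit ball $\mathbb B$. The Busemann volume has density $\omega_n$ divided by the volume of the unit ball of the Hilbert norm. The Holmes--Thompson volume has density equal to the volume of the dual ball divided by $\omega_n$. Both are projectively invariant. We denote either density by $\sigma$.

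Write $\mathcal C_\rho=\{(u,t)\mid \vert u\vert\leq\rho t\}$, and let $\kappa>1$.

\begin{defi}
A \emph{frame} at $p\in\Omega$ is an element $g\in G$ such that $[g\hat o]=p$ and
\[\mathcal C_{1/\kappa}\subset g^{-1}\mathcal C\subset\mathcal C_\kappa~.\]
\end{defi}

Benz\'ecri \cite{Bez60} proved that the projective group acts cocompactly on pointed properly convex open sets. Hence there is a frame at every point once $\kappa$ is large enough. We fix such a $\kappa$, for which moreover the identity is a frame. Every automorphism $\g$ is then a frame at $\g o$.

Computing in a frame, one sees that the volume of $B_\Omega(p,R)$ is bounded above and below by positive constants independent of $p$. Consequently, a ball of radius $R$ is covered by a bounded number of balls of radius $1$.

Fix closed Euclidean balls $B$ and $B^*$, centered at $\hat o$ and $\hat o^*$, and contained in the interiors of $\mathcal C_{1/\kappa}$ and of the dual cone of $\mathcal C_\kappa$ respectively.

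\begin{lemma}\label{l:frames}
Let $g$ and $h$ be frames at $p$ and $p'$. Then
\begin{enumerate}
\item $\pair{gb}{h^{-T}b^*}\asymp\norm{h^{-1}g}$ for all $b\in B$ and $b^*\in B^*$,
\item $e^{2d_\Omega(p,p')}\asymp\norm{h^{-1}g}\,\norm{g^{-1}h}$,
\item $\sigma(p)\asymp\norm{g}^{n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $A=h^{-1}g$ sends $\mathcal C_{1/\kappa}$ into $\mathcal C_\kappa$, where $b^*$ is comparable to the norm. There is $c>0$ such that $b\pm cu\in\mathcal C_{1/\kappa}$ for all $b\in B$ and all unit vectors $u$. Thus
\[2c\vert Au\vert\leq\vert A(b+cu)\vert+\vert A(b-cu)\vert\lesssim\pair{Ab}{b^*}\lesssim\norm A~,\]
which proves (1).

The vector $t\hat o-A\hat o$ belongs to $h^{-1}\mathcal C$ as soon as $t$ exceeds a fixed multiple of $\norm A$, and it does so only if $t\geq\pair{A\hat o}{\hat o^*}$. By (1), the infimum of these $t$ is comparable to $\norm A$. Exchanging $g$ and $h$ gives (2).

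Finally, the volume density of $g^{-1}\Omega$ at $o$ is comparable to $1$, and the Jacobian of $g$ at $o$ in the affine chart is $\pair{g\hat o}{\hat o^*}^{-(n+1)}$. So (3) follows from (1) with $h=\mathrm{Id}$.
\end{proof}

\subsection{The symmetric boundary}\label{ss:boundary}

Let $N=\partial(K+\mathbb B)$. For $y\in N$, let $\nu(y)$ be the outer unit normal and let $p(y)=y-\nu(y)$ be the nearest point of $K$. The map $y\mapsto(p(y),\nu(y))$ is a bi-Lipschitz homeomorphism onto the set of pairs formed by a point of $\partial K$ and an outer unit normal at this point. We identify $N$ with the symmetric boundary in this way. Its Lipschitz structure is the one used in \cite[Section 2.5]{GMT}, and the parametrization is classical \cite{Min62,Zah86}.

We use the following standard facts, see \cite{Sch14,Zah86}. The hypersurface $N$ is $\mathcal C^{1,1}$.\footnote{Almost everywhere on $N$ always refers to its surface measure $\dd y$, unless another measure is specified.} At almost every $y$, there is an orthonormal basis $u_1,\dots,u_{n-1}$ of $\nu(y)^\perp$ with
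\[\dd p(u_i)=c_iu_i~,\qquad\dd\nu(u_i)=s_iu_i~,\qquad c_i,s_i\geq0~,\qquad c_i+s_i=1~.\]
The ratios $s_i/c_i\in[0,\infty]$ are the \emph{principal curvatures}. For $I\subset\{1,\dots,n-1\}$, write $c_I=\prod_{i\in I}c_i$, $s_I=\prod_{i\in I}s_i$ and $u_I=\bigwedge_{i\in I}u_i$.

\begin{defi}
For $1\leq j\leq n$, the $j$-th \emph{curvature measure} on $N$ is
\[\Theta_j=\sum_{\vert I\vert=j-1}c_I\,s_{I^c}\ \dd y~.\]
\end{defi}

The area of $\partial(K+t\mathbb B)$ is $\int_N\prod_i(c_i+ts_i)\,\dd y$. By Steiner's formula, the coefficient $\Theta_j(N)$ of $t^{n-j}$ is a positive multiple of the intrinsic volume $V_{j-1}(K)$. In particular, $\Theta_j(N)>0$.

We lift points and supporting hyperplanes to
\[x(y)=(p,1)\in V~,\qquad \xi(y)=(-\nu,\pair p\nu)\in V^*~.\]
The form $\xi(y)$ is nonnegative on $\mathcal C$ and vanishes on $x(y)$. Viewing $\R^n$ as $\R^n\times\{0\}$, the basis $(x,u_1,\dots,u_{n-1},-\nu)$ of $V$ has determinant $\pm1$. Its dual basis is $(\hat o^*,u_1^*,\dots,u_{n-1}^*,\xi)$, where $u_i^*=(u_i,-\pair p{u_i})$. Differentiating, we get
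\begin{equation}\label{e:derivatives}
\dd x(u_i)=c_iu_i~,\qquad\dd\xi(u_i)=-s_iu_i^*~.
\end{equation}

An automorphism $\g$ of $\Omega$ acts on $N$ by the formulas
\[\g\,x(y)=\lambda_\g(y)\,x(\g y)~,\qquad\g^{-T}\xi(y)=\lambda^*_\g(y)\,\xi(\g y)~,\]
where $\lambda_\g(y)\asymp\vert\g x(y)\vert$ and $\lambda_\g^*(y)\asymp\vert\g^{-T}\xi(y)\vert$ are positive. This action is bi-Lipschitz, since $\g y$ is a smooth function of $(p(y),\nu(y))$.

\subsection{Divisible convex sets}\label{ss:divisible}

\begin{theo}[Benoist \cite{Ben97,Ben00,Ben04}]\label{t:benoist}
Let $\G$ divide a strictly convex set $\Omega$.
\begin{enumerate}
\item The boundary $\partial\Omega$ is $\mathcal C^1$, and $\G$ acts minimally on it.
\item If two geodesic rays have the same endpoint then, after a shift of time, the distance between their unit tangent vectors tends to $0$.
\item There is $c>0$ such that $\alpha_1(\mu(\g))$ and $\alpha_n(\mu(\g))$ are at least $c\,d_\Omega(o,\g o)-c^{-1}$ for all $\g\in\G$.
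\item If $\Omega$ is not an ellipsoid, then $\G\cap\SL(V)$ is Zariski dense in $\SL(V)$, and no nonzero linear form on $\{\sum_i v_i=0\}$ is bounded on $\mu(\G)$.
\end{enumerate}
\end{theo}

Item (3) is the projective Anosov property, see also \cite{GW12}. By item (1), the map $p:N\to\partial\Omega$ is a homeomorphism in this case.

\section{Upper bound}\label{s:upper}

In this section $\Omega$ is arbitrary. We prove the following statement, in which no group is involved.

\begin{theo}\label{t:upper}
There is a constant $C$ with the following property. Let $(g_i)$ be a family of frames at points $p_i$ satisfying $r\leq d_\Omega(o,p_i)\leq r+1$. Assume that each ball of radius $1$ contains $p_i$ for at most $m$ indices $i$. Then, for $1\leq j\leq n$,
\[\sum_iw_j(g_i)\leq Cm~.\]
\end{theo}

A discrete group of automorphisms acts properly on $\Omega$, so this implies the first part of Theorem \ref{t:counting}.

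The proof has two steps. To a frame $g$ we attach the set
\[E_g=\frac{gB}{\norm g}\times\frac{g^{-T}B^*}{\norm{g^{-1}}}\subset V\times V^*~,\]
which lies in a fixed bounded set. For a subspace $W\subset V$ of codimension $j$, let
\[\pi_W:V\times V^*\to V/W\times W^*\]
be the natural projection, whose target is a Euclidean space of dimension $n+1$. We first show that the sets $\pi_W(E_{g_i})$ have bounded overlap, and then estimate their volumes.

\subsection{Overlaps}

The kernel of $\pi_W$ is totally isotropic for the quadratic form $(x,\xi)\mapsto\pair x\xi$. The next lemma is thus a quantitative version of the spacelike property of \cite{GMT}.

\begin{lemma}\label{l:overlap}
Let $g$ and $h$ be frames at points $p$ and $p'$ whose distances to $o$ belong to $[r,r+1]$. If $\pi_W(E_g)$ meets $\pi_W(E_h)$, then $d_\Omega(p,p')$ is bounded by a constant independent of $r$ and $W$.
\end{lemma}

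\begin{proof}
Let $(x,\xi)\in E_g$ and $(x',\xi')\in E_h$ have the same image. Then $x-x'\in W$ and $\xi-\xi'$ vanishes on $W$. Hence $\pair{x-x'}{\xi-\xi'}=0$, that is,
\[\pair x{\xi'}+\pair{x'}\xi=\pair x\xi+\pair{x'}{\xi'}~.\]
By Lemma \ref{l:frames}, we have $\norm g\norm{g^{-1}}\asymp\norm h\norm{h^{-1}}\asymp e^{2r}$, so the right-hand side is comparable to $e^{-2r}$. The same lemma gives
\[\pair x{\xi'}\asymp\frac{\norm{h^{-1}g}}{\norm g\norm{h^{-1}}}~,\qquad\pair{x'}\xi\asymp\frac{\norm{g^{-1}h}}{\norm h\norm{g^{-1}}}~.\]
Both terms are positive, so each is $\lesssim e^{-2r}$. Multiplying these two bounds, we find $\norm{h^{-1}g}\norm{g^{-1}h}\lesssim1$. We conclude by Lemma \ref{l:frames}(2).
\end{proof}

\subsection{Proof of the upper bound}

\begin{proof}[Proof of Theorem \ref{t:upper}]
By Lemma \ref{l:overlap}, a point of $V/W\times W^*$ belongs to $\pi_W(E_{g_i})$ for $\lesssim m$ indices $i$. These sets lie in a fixed ball, so for every $W$,
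\begin{equation}\label{e:packing}
\sum_i\mathrm{vol}\,\pi_W(E_{g_i})\lesssim m~.
\end{equation}

Identify $V^*$ with $V$. Write $g=k\exp(\mu(g))k'$ with $k,k'$ orthogonal, and let $(\mathbf e_i)$ be the standard basis. Let $\zeta$ and $\zeta'$ be unit multivectors spanning $W^\perp$ and $W$. Up to constant factors, the image of the ellipsoid $gB$ in $V/W$ has volume
\[\vert\Lambda^jg^T\zeta\vert\geq\norm{\Lambda^jg}\,\vert\pair\zeta{k(\mathbf e_1\wedge\dots\wedge\mathbf e_j)}\vert~,\]
and the image of $g^{-T}B^*$ in $W^*$ has volume
\[\vert\Lambda^{n+1-j}g^{-1}\zeta'\vert\geq\norm{\Lambda^jg}\,\vert\pair{\zeta'}{k(\mathbf e_{j+1}\wedge\dots\wedge\mathbf e_{n+1})}\vert~.\]
The two scalar products have the same absolute value. The average of its square, for the rotation invariant probability measure on the Grassmannian, is a positive constant independent of $k$. By \eqref{e:weight}, the average of $\mathrm{vol}\,\pi_W(E_g)$ is therefore $\gtrsim w_j(g)$. Averaging \eqref{e:packing} over $W$ gives the theorem.
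\end{proof}

\section{Lower bound}\label{s:lower}

We now prove the second part of Theorem \ref{t:counting}. We first describe how curvature transforms under projective maps, and then estimate the curvature measures of shadows. In this section $\Omega$ is still arbitrary.

\subsection{Curvature tensors}

For almost every $y\in N$, set
\[q_j(y)=\sum_{\vert I\vert=j-1}c_I\,s_{I^c}\ (x\wedge u_I)\otimes(x\wedge u_I)\in\Lambda^jV\otimes\Lambda^jV~.\]
This tensor is symmetric and nonnegative. For a Borel set $A\subset N$, let $Q_j(A)=\int_Aq_j\,\dd y$. Since $1\leq\vert x\wedge u_I\vert\leq\vert x\vert$, we have
\begin{equation}\label{e:trace}
\tr Q_j(A)\asymp\Theta_j(A)~.
\end{equation}
The group $G$ acts on these tensors by $g\cdot q=(\Lambda^jg)\,q\,(\Lambda^jg)^T$.

\begin{prop}\label{p:transformation}
Let $\g$ be an automorphism of $\Omega$, with Jacobian $J_\g$ on $N$. Then, almost everywhere,
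\[q_j(\g y)\,J_\g(y)=\lambda_\g(y)^{-j}\,\lambda_\g^*(y)^{-(n+1-j)}\ \g\cdot q_j(y)~.\]
\end{prop}

\begin{proof}
Let $\star:\Lambda^{n+1-j}V^*\to\Lambda^jV$ be the isomorphism defined by the volume form. It is $G$-equivariant up to sign. Let $\epsilon(I)$ be the sign of the shuffle $(I,I^c)$. Consider the tensor valued $(n-1)$-form on $N$
\[\Xi(v_1,\dots,v_{n-1})=\sum_{\vert I\vert=j-1}\epsilon(I)\ \Big(x\wedge\bigwedge_{i\in I}\dd x(v_i)\Big)\otimes\star\Big(\xi\wedge\bigwedge_{i\notin I}\dd\xi(v_i)\Big)~.\]
In the dual bases of Section \ref{ss:boundary}, we have $\star(\xi\wedge u^*_{I^c})=\pm\epsilon(I)\,x\wedge u_I$, with a sign that does not depend on $I$. By \eqref{e:derivatives}, it follows that
\[\Xi(u_1,\dots,u_{n-1})=\pm q_j~.\]
In particular $q_j$ is measurable and does not depend on the choice of the $u_i$.

If $x$ and $\xi$ are multiplied by positive Lipschitz functions $f$ and $f^*$, then $\Xi$ is multiplied by $f^j(f^*)^{n+1-j}$. Indeed, the terms containing $\dd f$ or $\dd f^*$ disappear in the exterior products with $x$ and $\xi$. Now $x\circ\g=\lambda_\g^{-1}\g x$ and $\xi\circ\g=(\lambda^*_\g)^{-1}\g^{-T}\xi$. Hence the pull-back of $\Xi$ by $\g$ is
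\[\pm\lambda_\g^{-j}(\lambda^*_\g)^{-(n+1-j)}\ \g\cdot\Xi~.\]
Evaluating on $(u_1,\dots,u_{n-1})$ gives the formula up to sign. Both sides are nonnegative tensors, so they are equal.
\end{proof}

\subsection{Shadows}

Let $\G$ be a discrete group of automorphisms and let $R>0$. The \emph{shadow} of $\g\in\G$ is
\[\cO(\g)=\{y\in N\mid\textrm{the ray $[o,p(y))$ meets the closed ball $B_\Omega(\g o,R)$}\}~.\]
Implicit constants may now depend on $R$.

\begin{lemma}\label{l:shadow}
For every $\g\in\G$ and every Borel set $A\subset\g^{-1}\cO(\g)$,
\[\Theta_j(\g A)\asymp\frac{\tr(\g\cdot Q_j(A))}{\norm\g^j\,\norm{\g^{-1}}^{n+1-j}}~.\]
In particular, $\Theta_j(\cO(\g))\lesssim w_j(\g)$.
\end{lemma}

\begin{proof}
By Proposition \ref{p:transformation} and \eqref{e:trace}, it is enough to show that $\lambda_\g\asymp\norm\g$ and $\lambda^*_\g\asymp\norm{\g^{-1}}$ on $\g^{-1}\cO(\g)$. The upper bounds are clear.

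Let $y\in\g^{-1}\cO(\g)$. The segment from $\g^{-1}o$ to $p(y)$ contains a point $z_0$ of the closed ball $B_\Omega(o,R)$. Write
\[z=(z_0,1)=s\,x(y)+t\,\g^{-1}\hat o~,\qquad s,t\geq0~.\]
Applying $\hat o^*$ and Lemma \ref{l:frames}(1), we get $s\leq1$ and $t\lesssim\norm{\g^{-1}}^{-1}\leq 1$. Since $z_0$ stays in a compact subset of $\Omega$, applying $\xi(y)$ gives
\[1\lesssim\pair z{\xi(y)}=t\,\pair{\hat o}{\g^{-T}\xi(y)}\lesssim\frac{\lambda_\g^*(y)}{\norm{\g^{-1}}}~.\]
For the same reason, $z-c\hat o\in\mathcal C$ for some $c>0$ depending only on $R$. Thus
\[\norm\g\lesssim\pair{\g z}{\hat o^*}=s\lambda_\g(y)+t~.\]
This proves that $\lambda_\g(y)\gtrsim\norm\g$ when $\norm\g$ is large. The remaining $\g$ stay in a compact subset of $G$, where the bound is obvious.

The last assertion follows from $\tr(\g\cdot Q)\leq\norm{\Lambda^j\g}^2\tr Q$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:counting}]
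Assume that $\G$ divides $\Omega$, and choose $R$ such that every point of $\Omega$ is within $R$ of the orbit $\G o$. Set
\[\G_r=\{\g\in\G\mid\ \vert d_\Omega(o,\g o)-r\vert\leq R\}~.\]
For $y\in N$, the point of the ray $[o,p(y))$ at distance $r$ from $o$ is within $R$ of some $\g o$, and then $\g\in\G_r$. So the shadows of the elements of $\G_r$ cover $N$. By Lemma \ref{l:shadow},
\[0<\Theta_j(N)\leq\sum_{\g\in\G_r}\Theta_j(\cO(\g))\lesssim\sum_{\g\in\G_r}w_j(\g)~.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:exponent}]
By the lower bound, the series $\sum_\g e^{-s\phi_j(\mu(\g))}$ diverges at $s=1$. On the Weyl chamber, we have $\phi_j\geq\alpha_1$ for $j\geq2$, and $\phi_1\geq\alpha_n$. By Theorem \ref{t:benoist}(3) and the upper bound, for $s>1$ the series is dominated by a multiple of $\sum_{r\in\mathbb N}e^{-(s-1)cr}$, which is finite.
\end{proof}

\section{Ergodic components}\label{s:ergodic}

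This section contains the proofs of Theorems \ref{t:main} and \ref{t:curvature}. Throughout, $\G$ divides a strictly convex set $\Omega$ which is not an ellipsoid. After passing to a subgroup of finite index, which is harmless for Theorem \ref{t:curvature}, we assume that $\G$ is torsion free. We first prove that each $\Theta_j$ is ergodic, then compute the Liouville measure, and conclude with Hopf's argument.

\subsection{Ergodicity of the curvature measures}

\begin{lemma}\label{l:positive}
Let $A\subset N$ be a $\G$-invariant Borel set with $\Theta_j(A)>0$. Then $Q_j(A\cap U)$ is positive definite for every nonempty open set $U\subset N$.
\end{lemma}

\begin{proof}
Let $\mathcal R(U)\subset\Lambda^jV$ be the range of $Q_j(A\cap U)$. It is the smallest subspace containing the range of $q_j(y)$ for almost every $y\in A\cap U$. Hence it increases with $U$, and $\mathcal R(\g U)=\g\mathcal R(U)$ by Proposition \ref{p:transformation}.

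For $y\in N$, the space $\mathcal R(U)$ is the same for all sufficiently small neighbourhoods $U$ of $y$. Call it $\mathcal R_y$. Then $\mathcal R_{\g y}=\g\mathcal R_y$, and $\mathcal R_{y'}\subset\mathcal R_y$ for $y'$ close to $y$. The set where $\dim\mathcal R_y$ is smallest is thus open, nonempty and invariant. By minimality of the action, it is all of $N$. So $\mathcal R_y$ is locally constant, hence constant since $N$ is connected.

This subspace is $\G$-invariant, and it is nonzero because $\Theta_j(A)>0$. By Theorem \ref{t:benoist}(4), $\G$ acts irreducibly on $\Lambda^jV$. Therefore $\mathcal R_y=\Lambda^jV$ for all $y$.
\end{proof}

Choose two relatively open sets $O_1,O_2\subset K$ that are disjoint and meet $\partial K$. Choose nonempty open sets $U_1,U_2\subset N$ such that $p(\overline{U_i})\subset O_i$. By strict convexity, the midpoints of the segments joining $K\setminus O_i$ to $p(\overline{U_i})$ form a compact subset of $\Omega$. Enlarge $R$ so that $B_\Omega(o,R)$ contains these two compact sets. Every point $\g^{-1}o$ lies outside $O_1$ or outside $O_2$, so $\g^{-1}\cO(\g)$ contains $U_1$ or $U_2$.

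\begin{prop}\label{p:ergodic}
For all $\g\in\G$, we have $\Theta_j(\cO(\g))\asymp w_j(\g)$. Moreover, every $\G$-invariant Borel set is null or conull for $\Theta_j$.
\end{prop}

\begin{proof}
Let $A$ be an invariant Borel set with $\Theta_j(A)>0$. By Lemma \ref{l:positive} and the choice of $R$, there is $c_A>0$ such that $Q_j(A\cap\g^{-1}\cO(\g))\geq c_A\,\mathrm{Id}$ for all $\g$. Lemma \ref{l:shadow} then gives
\begin{equation}\label{e:density}
\Theta_j(A\cap\cO(\g))\gtrsim w_j(\g)\gtrsim\Theta_j(\cO(\g))~,
\end{equation}
with constants depending on $A$ but not on $\g$. The case $A=N$ is the first assertion.

Let $F\subset N\setminus A$ be compact, and let $F_r$ be the union of the shadows $\cO(\g)$, $\g\in\G_r$, that meet $F$. These shadows cover $F$. Their multiplicity is bounded independently of $r$: if $y\in\cO(\g)$, then $\g o$ is within $3R$ of the point of $[o,p(y))$ at distance $r$ from $o$. Summing \eqref{e:density}, we obtain
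\[\Theta_j(F)\lesssim\Theta_j(A\cap F_r)~.\]

By strict convexity, Hilbert balls of radius $R$ have Euclidean diameter tending to $0$ as their centers tend to $\partial\Omega$. As $p:N\to\partial\Omega$ is a homeomorphism, the diameters of the shadows tend to $0$ as $r\to+\infty$. So $F_r$ is contained in any given neighbourhood of $F$ for $r$ large. Since $F$ is closed and disjoint from $A$, the right-hand side tends to $0$. Thus $\Theta_j(F)=0$, and $\Theta_j(N\setminus A)=0$ by inner regularity.
\end{proof}

\subsection{The Liouville measure}

For distinct $a,b\in N$, write $x_a=x(a)$, $\xi_a=\xi(a)$, and
\[D_{ab}=\pair{x_a}{\xi_b}>0~.\]
The unit speed geodesic from $p(a)$ to $p(b)$ is $t\mapsto[z]$, where
\[z=e^{-t}\frac{x_a}{D_{ab}}+e^{t}\frac{x_b}{D_{ba}}~.\]
This identifies the unit tangent bundle of $\Omega$ with $\{(a,b,t)\mid a\neq b\}$. The geodesic flow acts by translation of $t$.

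The exterior product $\Lambda^{n+1-j}V\times\Lambda^jV\to\R$ is a perfect pairing. It induces a $G$-invariant pairing of symmetric tensors, characterized by $\langle\!\langle\zeta\otimes\zeta,\zeta'\otimes\zeta'\rangle\!\rangle=(\zeta\wedge\zeta')^2$. Define a measure on the pairs of distinct points of $N$ by
\[M_j=\frac{\langle\!\langle q_{n+1-j}(a),q_j(b)\rangle\!\rangle}{D_{ab}^{\,n+1-j}\,D_{ba}^{\,j}}\ \dd a\,\dd b~.\]
We have $D_{\g a,\g b}=D_{ab}/(\lambda_\g(a)\lambda^*_\g(b))$. Together with Proposition \ref{p:transformation}, this shows that $M_j$ is $\G$-invariant. Since $\G$ commutes with the flow, the measure
\[\frac{2^{1-n}}n\,M_j\otimes\dd t\]
descends to a finite flow invariant measure on $SM$. We call it $m_j$.

\begin{prop}\label{p:liouville}
The Liouville measure is $L=m_1+\dots+m_n$.
\end{prop}

\begin{proof}
The Hilbert norms are $\mathcal C^1$ and strictly convex, so the Legendre transform is a homeomorphism. It sends $(a,b,t)$ to the covector $\eta=\frac12\dd\log(\xi_a/\xi_b)$ at $[z]$. The map $(a,b,t,\tau)\mapsto([z],\tau\eta)$, $0<\tau<1$, is therefore a locally Lipschitz bijection onto the open unit ball bundle of $T^*\Omega$ minus the zero section. We compute its Jacobian and apply the area formula.

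The pair $([z],\eta)$ is a smooth function of $(x_a,\xi_a,x_b,\xi_b,t)$, on the manifold defined by $\pair{x_a}{\xi_a}=\pair{x_b}{\xi_b}=0$ and $D_{ab},D_{ba}>0$. Let $\dd_a$ and $\dd_b$ be the partial differentials with respect to $(x_a,\xi_a)$ and $(x_b,\xi_b)$. Using $\pair z{\xi_a}=e^t$ and $\pair z{\xi_b}=e^{-t}$, we find that the tautological form pulls back to
\[\vartheta=\tfrac12\big(e^{-t}\pair{\dd z}{\xi_a}-e^t\pair{\dd z}{\xi_b}\big)=\dd t-\tfrac12\dd_a\log D_{ba}+\tfrac12\dd_b\log D_{ab}+\vartheta'~,\]
where $\vartheta'$ is a combination, with smooth coefficients, of $\pair{x_a}{\dd\xi_a}$ and $\pair{x_b}{\dd\xi_b}$. By \eqref{e:derivatives}, these two forms and their differentials vanish on almost every tangent space of $N\times N\times\R$. On these spaces we thus have
\[\dd\vartheta=\tfrac12\dd_a\dd_b\log(D_{ab}D_{ba})~.\]

Denote by $u_i,c_i,s_i$ the principal data at $a$, and by $u'_l,c'_l,s'_l$ those at $b$. Let $H_{il}$ be the mixed second derivative of $\log(D_{ab}D_{ba})$ in the directions $u_i$ and $u'_l$. The symplectic volume pulls back to $\tau^{n-1}\dd\tau\wedge\vartheta\wedge(\dd\vartheta)^{n-1}/(n-1)!$. Integrating in $\tau$ gives
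\begin{equation}\label{e:liouville}
L=\frac{2^{1-n}}n\,\vert\det H\vert\ \dd a\,\dd b\,\dd t~.
\end{equation}

It remains to expand $\det H$. Let $E=\ker\xi_a\cap\ker\xi_b$. Let $f_i$ be the projection of $u_i$ to $E$ along $x_a$, and $f'_l$ the projection of $u'_l$ to $E$ along $x_b$. These form two bases of $E$, whose dual bases are the restrictions of the $u_i^*$ and of the $u'^*_l$. Write $f_i=\sum_lP_{il}f'_l$. By \eqref{e:derivatives},
\[-H_{il}=\frac{c_i\,P_{il}\,s'_l}{D_{ab}}+\frac{s_i\,(P^{-1})_{li}\,c'_l}{D_{ba}}~.\]
For any square matrices $X$ and $Y$, we have
\[\det(X+Y)=\sum_{\vert I\vert=\vert J\vert}\epsilon(I)\epsilon(J)\det X_{I,J}\det Y_{I^c,J^c}~,\]
and Jacobi's identity reads $\det(P^{-T})_{I^c,J^c}=\epsilon(I)\epsilon(J)\det P_{I,J}/\det P$. Hence
\[\vert\det H\vert=\frac1{\vert\det P\vert}\sum_{\vert I\vert=\vert J\vert}\frac{c_I\,s_{I^c}\,s'_J\,c'_{J^c}\,(\det P_{I,J})^2}{D_{ab}^{\,\vert I\vert}\,D_{ba}^{\,n-1-\vert I\vert}}~.\]

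The dual bases of Section \ref{ss:boundary} give
\[\det(x_a,f_1,\dots,f_{n-1},x_b)=\pm D_{ba}~,\qquad\det(x_a,f'_1,\dots,f'_{n-1},x_b)=\pm D_{ab}~.\]
It follows that $\vert\det P\vert=D_{ba}/D_{ab}$ and that
\[x_a\wedge u_I\wedge x_b\wedge u'_{J^c}=x_a\wedge f_I\wedge x_b\wedge f'_{J^c}=\pm D_{ab}\det P_{I,J}~.\]
The terms with $\vert I\vert=n-j$ in $\vert\det H\vert$ therefore add up to the density of $M_j$. We conclude by \eqref{e:liouville}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:liouville}, $L$ is the sum of the invariant measures $m_j$. Let $U$ and $U'$ be nonempty open subsets of $N$ with disjoint closures. On $U\times U'$ we have $D_{ab}\asymp D_{ba}\asymp1$, and $Q_{n+1-j}(U)$ is positive definite by Lemma \ref{l:positive}. So, for all Borel sets $A\subset U'$,
\begin{equation}\label{e:marginal}
M_j(U\times A)\asymp\langle\!\langle Q_{n+1-j}(U),Q_j(A)\rangle\!\rangle\asymp\Theta_j(A)~,
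\end{equation}
with constants depending on $U$ and $U'$. Since $\Theta_j$ has full support by Lemma \ref{l:positive}, the measure $m_j$ is nonzero and has full support. Let $\bar m_j$ be the proportional probability measure.

Let $f$ be a continuous function on $SM$, and let $f^+$ be the upper limit of its forward Birkhoff averages. By Theorem \ref{t:benoist}(2), $f^+(a,b,t)$ depends only on $b$. It thus defines a $\G$-invariant Borel function on $N$, which is $\Theta_j$-almost everywhere constant by Proposition \ref{p:ergodic}. If $A$ is null for $\Theta_j$, then $\{b\in A\}$ is null for $M_j$. So $f^+$ equals the same constant $m_j$-almost everywhere. By Birkhoff's theorem, $m_j$ is ergodic and
\begin{equation}\label{e:basin}
f^+(b)=\int f\,\dd\bar m_j\qquad\textrm{for $\Theta_j$-almost every $b$.}
\end{equation}

Suppose that $\bar m_j=\bar m_l$. Then $M_j$ and $M_l$ are proportional. Covering $N$ by finitely many sets $U'$ as in \eqref{e:marginal}, we get $\Theta_j(A)\asymp\Theta_l(A)$ for all Borel sets $A\subset N$. Applying this to shadows and using Proposition \ref{p:ergodic}, we find $w_j(\g)\asymp w_l(\g)$ for all $\g\in\G$. In other words, $\phi_j-\phi_l$ is bounded on $\mu(\G)$. By Theorem \ref{t:benoist}(4), this forces $j=l$. The $\bar m_j$ are thus distinct ergodic probability measures, hence mutually singular.
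\end{proof}

\begin{proof}[Proof of Theorem \ref{t:curvature}]
Ergodicity is Proposition \ref{p:ergodic}. For $j\neq l$, choose $f$ with different integrals for $\bar m_j$ and $\bar m_l$. Then \eqref{e:basin} shows that $\Theta_j$ and $\Theta_l$ are mutually singular.

The densities of the $\Theta_j$ are the coefficients of the polynomial $\prod_i(c_i+ts_i)$. So this polynomial is a monomial almost everywhere, which means that $c_is_i=0$ for all $i$. The set where exactly $n-j$ curvatures are infinite then carries $\Theta_j$, and $\Theta_j(N)>0$.
\end{proof}

\begin{rmk}
The measure $\Theta_n$ projects to the surface measure of $\partial\Omega$. By \eqref{e:basin}, Lebesgue almost every vector of $SM$ equidistributes to $\bar m_n$ in forward time, so $\bar m_n$ is the forward SRB measure. Time reversal exchanges $m_j$ and $m_{n+1-j}$.
\end{rmk}

\section{Volume of balls}\label{s:volume}

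We return to an arbitrary convex body $K$ and prove Theorem \ref{t:volume}. We write the volume in polar coordinates, bound the integrand in $L^2$, and compute its limit almost everywhere.

For $p\in\partial K$ and $\rho\geq0$, let $s=s(p,\rho)\in[0,1)$ be defined by $d_\Omega(o,sp)=\rho$. With $a=a(p)$, we have
\begin{equation}\label{e:radial}
1-s=e^{-2\rho}\,\frac{a+s}a~,\qquad\frac{\partial s}{\partial\rho}=\frac{2(a+s)(1-s)}{1+a}\asymp e^{-2\rho}~.
\end{equation}
Set $h=\pair p{\nu(p)}$ and
\[F(p,\rho)=e^{-(n-1)\rho}\,\sigma(sp)\,s^{n-1}\,h\,\frac{\partial s}{\partial\rho}~.\]
Then
\begin{equation}\label{e:polar}
\Vol B_\Omega(o,r)=\int_0^re^{(n-1)\rho}\int_{\partial K}F(p,\rho)\,\dd p\,\dd\rho~.
\end{equation}

\subsection{An $L^2$ estimate}

\begin{lemma}\label{l:L2}
The integrals $\int_r^{r+1}\int_{\partial K}F^2\,\dd p\,\dd\rho$ are bounded independently of $r\geq0$.
\end{lemma}

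\begin{proof}
Let $\mathcal A=\{p\in\Omega\mid r\leq d_\Omega(o,p)\leq r+1\}$. By \eqref{e:radial}, the integral is at most a constant times
\[e^{-2nr}\int_{\mathcal A}\sigma\ \dd\!\Vol~.\]
Choose a maximal $1$-separated family $(p_i)$ in $\mathcal A$, and a frame $g_i$ at each $p_i$. The balls $B_\Omega(p_i,1)$ cover $\mathcal A$ and have bounded volume.

Let $g$ be a frame at a point of $B_\Omega(p_i,1)$. The norms of $g^{-1}g_i$ and $g_i^{-1}g$ are at least $1$, and their product is bounded by Lemma \ref{l:frames}(2). So $\norm g\asymp\norm{g_i}$. By Lemma \ref{l:frames} and \eqref{e:weight}, on this ball we have
\[e^{-2nr}\sigma\asymp\frac{\norm{g_i}^{n+1}}{(\norm{g_i}\norm{g_i^{-1}})^n}=w_1(g_i)~.\]
The integral is thus $\lesssim\sum_iw_1(g_i)$, which is bounded by Theorem \ref{t:upper}.
\end{proof}

\subsection{Proof of the asymptotic formula}

The following computation is essentially that of \cite{BBV10}. We include it for completeness.

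\begin{lemma}\label{l:pointwise}
For almost every $p\in\partial K$,
\[\lim_{\rho\to+\infty}F(p,\rho)=F_\infty(p):=\sqrt{k(p)}\left(\frac a{2h(1+a)}\right)^{\frac{n-1}2}~.\]
\end{lemma}

\begin{proof}
By Alexandrov's theorem, almost every $p$ is the origin of orthonormal coordinates $(u,w)\in\R^{n-1}\times\R$ in which $K$ is locally the epigraph of a function $\frac12S(u)+o(\vert u\vert^2)$. Here $S$ is a nonnegative quadratic form of determinant $k(p)$. The point $sp$ has coordinates $(O(\epsilon),\epsilon)$, where $\epsilon=(1-s)h$.

Apply the map $(u,w)\mapsto(u/\sqrt\epsilon,w/\epsilon)$, of determinant $\epsilon^{-(n+1)/2}$. As $\epsilon\to0$, the image of $K$ converges on compact sets to $\{w\geq\frac12S(u)\}$, and the image of $sp$ converges to the interior point $(0,1)$. The Hilbert norms at these points therefore converge, uniformly on compact sets, to the seminorm
\[(u,w)\mapsto\sqrt{\tfrac12S(u)+\tfrac14w^2}~.\]
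If $k(p)>0$, this is a Euclidean norm, of volume density $2^{-(n+1)/2}\sqrt{k(p)}$. If $k(p)=0$, the volumes of the unit balls tend to infinity and those of the dual balls tend to $0$. In both cases and for both volumes,
\[(2\epsilon)^{\frac{n+1}2}\,\sigma(sp)\longrightarrow\sqrt{k(p)}~.\]
By \eqref{e:radial}, we have $h\,\partial s/\partial\rho\sim2\epsilon$ and $\epsilon\sim e^{-2\rho}h(1+a)/a$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:volume}]
Consider the functions $(p,t)\mapsto F(p,r+t)$ on the finite measure space $\partial K\times[0,1]$. They are bounded in $L^2$ by Lemma \ref{l:L2}, and they converge almost everywhere to $F_\infty$ by Lemma \ref{l:pointwise}. By Vitali's theorem, they converge in $L^1$.

Set $\mathcal I(\rho)=\int_{\partial K}F(p,\rho)\,\dd p$ for $\rho\geq0$, and $\mathcal I(\rho)=0$ for $\rho<0$. By \eqref{e:polar},
\[e^{-(n-1)r}\Vol B_\Omega(o,r)=\sum_{l\geq0}\int_l^{l+1}e^{-(n-1)t}\,\mathcal I(r-t)\,\dd t~.\]
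The $l$-th term is $\lesssim e^{-(n-1)l}$ uniformly in $r$. As $r\to+\infty$, it converges to $\int_l^{l+1}e^{-(n-1)t}\dd t\cdot\int_{\partial K}F_\infty$. Hence
\[\lim_{r\to+\infty}e^{-(n-1)r}\Vol B_\Omega(o,r)=\frac1{n-1}\int_{\partial K}F_\infty(p)\,\dd p~.\]
Since $\sinh^{n-1}r\sim2^{1-n}e^{(n-1)r}$, this is the formula of the theorem.
\end{proof}

\end{document}
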